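\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}^{n-1}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}

\title[Partial regularity for cohesive cracks]{Partial regularity for cohesive cracks\\ in linearized elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
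We study local minimizers of a cohesive fracture energy in linearized elasticity, in any dimension $n\ge2$ and with a free crack path. The surface density is a bounded concave function of the opening which vanishes at zero like $t^\theta$, $0<\theta<1$. We prove that, near $\HH$-almost every one of its points, the crack is a single $C^{1,\alpha}$ hypersurface. Moreover, the displacement is smooth outside a closed set of dimension at most $n-1+\theta/(2-\theta)$.
\end{abstract}
\maketitle
{\small\tableofcontents}

\section{Introduction}

In the cohesive theory of fracture, which goes back to {\sc Barenblatt} \cite{Bar}, the energy spent on a crack builds up gradually as its lips separate. The variational form of the theory, see {\sc Bourdin, Francfort and Marigo} \cite{BFM}, leads to the functional
\begin{equation}\label{eq:F}
F(u;\Omega)=\int_\Omega \C e(u):e(u)\dd x+\int_{J_u\cap\Omega} g(|[u]|)\dd\HH .
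\end{equation}
Here $u\colon\Omega\subset\R^n\to\R^n$ is the \emph{displacement}, $e(u)$ is its symmetrized gradient, the jump set $J_u$ is the \emph{crack}, and $[u]$ is the \emph{opening}. The density $g$ is concave, vanishes at zero, and tends to the fracture toughness at infinity. We consider laws with $g(t)\sim t^\theta$ at small openings, where $0<\theta<1$. Power laws of this kind arise in ductile fracture \cite{FCO} and as limits of phase-field models \cite{CFI16,CFI25}. We ask whether the crack of a minimizer is a surface in the classical sense.

Much is known for brittle fracture, where $g$ is constant. The scalar case is the Mumford--Shah problem, whose partial regularity theory is presented in \cite{AFP,David}. In linearized elasticity, {\sc Conti, Focardi and Iurlano} \cite{CFI19} and {\sc Chambolle, Conti and Iurlano} \cite{CCI} showed that the crack is essentially closed. Its $C^{1,\alpha}$ regularity was obtained by {\sc Babadjian, Iurlano and Lemenant} \cite{BIL} for connected planar cracks, by {\sc Labourie and Lemenant} \cite{LL} for separating cracks, and by {\sc Friedrich, Labourie and Stinson} \cite{FLS1} almost everywhere for arbitrary planar cracks. For recent progress see \cite{Lab,LLN}. Essential closedness also holds for cohesive densities that are bounded away from zero \cite{FLS2}.

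This theory rests on a lower bound for the cost of a crack per unit area, which is lost when $g(0^+)=0$. For such laws, {\sc Caffarelli, Cagnetti and Figalli} \cite{CCaF} studied scalar displacements whose crack is confined to a given hyperplane, and {\sc Dal Maso and Garroni} \cite{DMG} proved gradient bounds for smooth local minimizers. We know of no result on the regularity of the crack for \eqref{eq:F}. A priori, cracks with tiny openings could be dense in $\Omega$, or could branch off from every part of a large crack.

\smallskip\noindent\textbf{A partial regularity result.} We show that neither of these things happens. Precise statements are given in Theorems \ref{th:eps} and \ref{th:main}.

\begin{theorem*}
Let $n\ge2$, $0<\theta<1$, $0<\alpha<\theta/2$, and let $u$ be a local minimizer of \eqref{eq:F}. Then $\HH$-almost every point of $J_u$ has a neighborhood in which $J_u$ is a $C^{1,\alpha}$ graph. The closure of $J_u$ has dimension at most $n-1+\frac{\theta}{2-\theta}$, and $u$ is smooth outside it.
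\end{theorem*}

No topological assumption is made on the crack, the tensor $\C$ may be anisotropic, and $u$ need not be bounded.

\smallskip\noindent\textbf{Strategy of the proof.} In a ball of radius $r$, a displacement of size $t$ costs $t^2r^{n-2}$ if it is accommodated elastically and $t^\theta r^{n-1}$ if it is accommodated by a crack. The two costs balance at the energy $r^{n-1+\gamma}$, where $\gamma=\theta/(2-\theta)$. Secondary cracks should therefore disappear once the normalized excess over a flat crack is much smaller than $r^\gamma$. This is our epsilon-regularity theorem. At a typical jump point, however, differentiation theorems only say that the excess tends to zero, with no rate.

The rate comes from a competitor that removes a layer of thickness $h$ on each side of the main crack and translates the remaining material towards it. The resulting mismatch costs $h^\theta$ times the excess, up to logarithms. It follows that the excess decays \emph{on average} along the crack with any exponent below $\theta$, even when secondary cracks carry most of it. Since $\theta>\gamma$, almost every point reaches the threshold.

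To carry this out, we must distinguish the main crack from the secondary ones and control its holes, without truncations or a coarea formula. That a large jump and a Korn-type inequality together bound the holes of a brittle crack is the idea of \cite{FLS1}, where the planar piecewise Korn inequality is used; in \cite{Lab} holes are measured by projections. Here we construct a strict calibration, whose defect controls the normal and both traces of $u$ on the main crack, and we then bound the holes by slicing. The calibration is built from conservative vector fields, which {\sc Friedrich, Perugini and Solombrino} \cite{FPS} used to prove lower semicontinuity. We also use the replacement of $u$ by rigid motions on Whitney cubes, as in \cite{CCI}, and the harmonic approximation scheme of {\sc De Giorgi}.

\smallskip\noindent\textbf{Organization of the paper.} Section \ref{sec:notions} contains the definitions and the main results, and Section \ref{sec:prelim} a Korn--Poincar\'e inequality for \eqref{eq:F}. The proofs are in Section \ref{sec:proof}, which opens with a list of the intermediate steps. Appendix \ref{app} shows that the Dirichlet problem has minimizers.

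\section{Basic notions and main results}\label{sec:notions}

\subsection{Basic notions}

Let $\Omega\subset\R^n$ be open, $n\ge2$. We write $\lambda B$ for the concentric dilate of a ball $B$, $Q_s=(-s,s)^n$, and $t\wedge1=\min\{t,1\}$. A \emph{rigid motion} is an affine map with skew-symmetric gradient.

\smallskip\noindent\textbf{The energy.} The tensor $\C$ is self-adjoint and positive definite on symmetric matrices. The function $g\colon[0,\infty)\to[0,\infty)$ is concave and nondecreasing, and
\begin{equation}\label{eq:g}
C_g^{-1}(t^\theta\wedge1)\le g(t)\le C_g(t^\theta\wedge1)\qquad\text{for some }\theta\in(0,1),\ C_g\ge1 .
\end{equation}
In particular, $g(t)/t$ is strictly decreasing. We set $\gamma:=\theta/(2-\theta)$, so that $\gamma<\theta$.

\smallskip\noindent\textbf{Local minimizers.} We work in the space $GSBD(\Omega)$ of {\sc Dal Maso} \cite{DM}. The jump set $J_u$ consists of the points where $u$ has two distinct approximate limits $u^\pm$ on the two sides of a hyperplane with normal $\nu_u$, and $[u]=u^+-u^-$. A function $u\in GSBD(\Omega)$ is a \emph{local minimizer} if $F(u;\Omega)<\infty$ and $F(u;\Omega)\le F(\hat u;\Omega)$ for all $\hat u\in GSBD(\Omega)$ with $\{u\ne\hat u\}\subset\subset\Omega$. We write $S:=\overline{J_u}\cap\Omega$.

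\smallskip\noindent\textbf{Flat cracks.} A \emph{profile} is a triple $p=(a^+,a^-,\nu)\in\R^n\times\R^n\times\mathbb S^{n-1}$ with $a^+\ne a^-$. Each $z\in J_u$ has a profile $p(z)=(u^+,u^-,\nu_u)(z)$. We set
\[
g_p:=g(|a^+-a^-|),\qquad H_{x,p}:=x+\nu^\perp,\qquad U_{x,p}(y):=a^\pm\quad\text{for }\pm(y-x)\cdot\nu>0 .
\]

\smallskip\noindent\textbf{The excess.} We charge a jump $(z,z',\nu')$ either its full cost or its distance from $p$:
\begin{align*}
d_p(z,z',\nu')&:=\min\big\{|z-a^+|+|z'-a^-|+|\nu'-\nu|^2,\ |z'-a^+|+|z-a^-|+|\nu'+\nu|^2\big\},\\
w_p(z,z',\nu')&:=\min\big\{g(|z-z'|),\,d_p(z,z',\nu')\big\},\\
\E_p(u;A)&:=\int_A\big(1+|e(u)|^2\big)\dd x+\int_{J_u\cap A}w_p(u^+,u^-,\nu_u)\dd\HH .
\end{align*}
The normalized cost of a displacement $t$ at scale $\ell$ is
\[
\psi_\ell(t):=\min\{t^2/\ell,\ t^\theta,\ 1\}.
\]
For a large constant $\Lambda$, fixed in Lemma \ref{lem:two}, the \emph{normalized excess} is
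\begin{equation}\label{eq:X}
X_p(x,r):=\frac{\E_p(u;B(x,\Lambda r))}{r^{n-1}}+\sum_\pm\fint_{B(x\pm\frac r2\nu,\frac r8)}\psi_r(|u-a^\pm|)+\Big(\fint_{B(x,\Lambda r)}|u-U_{x,p}|\wedge1\Big)^2 .
\end{equation}

\subsection{Main results}

In both statements, $u$ is a local minimizer and $\alpha\in(\gamma/2,\theta/2)$.

\begin{theorem}[Epsilon-regularity]\label{th:eps}
For each profile $p_0$ there are $\Lambda\ge1$ and $\eps_{\rm reg}>0$, depending on $n,\C,g,\alpha,p_0$, with the following property. If $B(x,\Lambda r)\subset\Omega$,
\[
|p-p_0|\le\eps_{\rm reg}\qquad\text{and}\qquad X_p(x,r)\le\eps_{\rm reg}\,r^\gamma,
\]
then in $B(x,r/16)$ both $J_u$ and $S$ coincide with the graph of a $C^{1,\alpha}$ function over $H_{x,p}$.
\end{theorem}

\begin{theorem}[Partial regularity]\label{th:main}
We have $\mathcal H^{n-1+\gamma}(S)=0$ and $u\in C^\infty(\Omega\setminus S;\R^n)$. There is a relatively closed set $\Sigma\subset S$ with
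\[
\HH(\Sigma\cap J_u)=0
\]
such that $S\setminus\Sigma=J_u\setminus\Sigma$ is an embedded $C^{1,\alpha}$ hypersurface.
\end{theorem}

\begin{remark}
(i) The set $\Sigma$ carries no energy. Together with Proposition \ref{prop:exist}, the theorem thus gives a solution of the Dirichlet problem whose energy in $\Omega$ is that of a smooth displacement jumping across a $C^{1,\alpha}$ hypersurface.

(ii) The proof shows that the points $z\in\Sigma\cap J_u$ with $X_{p(z)}(z,r)\to0$ as $r\to0$ form a set of dimension at most $n-1-(2\alpha-\gamma)$.

(iii) We do not prove that $\HH(S\setminus J_u)=0$. Laws with $g'(0)<\infty$ are not covered: formally they have $\theta=\gamma=1$, whereas we use $\gamma<\theta$.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

In this section $u$ is any $GSBD$ function of finite energy.

\subsection{Slicing and elementary inequalities}

We use the following facts from \cite[Theorems 6.2, 8.1 and 9.1]{DM}. The set $J_u$ is countably $(\HH,n-1)$-rectifiable. For every $\xi\in\mathbb S^{n-1}$ and almost every line $L$ parallel to $\xi$, the restriction of $u\cdot\xi$ to $L$ is in $SBV_{\rm loc}$, has derivative $e(u)\xi\cdot\xi$, jumps only on $L\cap J_u$, and has one-sided limits $u^\pm\cdot\xi$ there. Hence, for $h$ bounded and Lipschitz,
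\begin{equation}\label{eq:chain}
\partial_\xi\big(h(u\cdot\xi)\big)=h'(u\cdot\xi)\,e(u)\xi\cdot\xi\,\mathcal L^n+[h(u\cdot\xi)]\,(\nu_u\cdot\xi)\,\HH\res J_u .
\end{equation}

The function $\psi_\ell(t)$ is nondecreasing in $t$ and nonincreasing in $\ell$, and it changes by a bounded factor when $\ell$ does. For $\ell,\lambda\le1\le N$ one checks that
\begin{gather}
\psi_\ell(Nt)\le N^2\psi_\ell(t),\qquad\psi_{\lambda\ell}(\lambda t)\le\lambda^\theta\psi_\ell(t)\quad\text{if }t\le1,\label{eq:psi1}\\
t\wedge1\le\psi_\ell(t)+\ell,\qquad t^\theta\wedge1\le\psi_\ell(t)+\ell^\gamma,\label{eq:psi2}\\
\psi_\ell(t)\le s<1\quad\Longrightarrow\quad t\le\max\{\sqrt{\ell s},\,s^{1/\theta}\}.\label{eq:psi3}
\end{gather}
The maximum in \eqref{eq:psi3} equals $\sqrt{\ell s}$ exactly when $s\le\ell^\gamma$.

Let $R$ be affine and $V\subset B(x,\ell)$ with $|V|\ge c\ell^n$. Then $|R|\ge c'\|R\|_{L^\infty(B(x,\ell))}$ on half of $V$, so
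\begin{equation}\label{eq:affine}
\psi_\ell\big(\|R\|_{L^\infty(B(x,\ell))}\big)\le C\fint_V\psi_\ell(|R|),
\end{equation}
and likewise with $t\wedge1$ in place of $\psi_\ell(t)$. In particular, no rigid motion is close in measure to $U_{y,p}$ on a ball in which each of the two values occupies a fixed fraction of the volume.

\subsection{A Korn--Poincar\'e inequality}

The next lemma follows the slicing argument of {\sc Chambolle, Conti and Francfort} \cite{CCF}.

\begin{lemma}\label{lem:korn}
Let $V\subset B(x,\ell)$ be open and convex, with $|V|\ge c\ell^n$. There is a rigid motion $R$ such that
\[
\fint_V\psi_\ell(|u-R|)\le C\ell^{1-n}F(u;V),\qquad C=C(n,c,\C,g).
\]
\end{lemma}

\begin{proof}
Put $q(y,z):=\ell^{-1}|(u(y)-u(z))\cdot(y-z)|$. For almost all $y,z\in V$, slicing and the Cauchy--Schwarz inequality give
\[
\psi_\ell(q(y,z))\le C\int_{[y,z]}|e(u)|^2+C\sum_{[y,z]\cap J_u}g(|[u]|).
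\]
Integrating in polar coordinates, $\fint_V\fint_V\psi_\ell(q)\le C\ell^{1-n}F(u;V)$. We can therefore pick $y_0,\dots,y_n$, close to the vertices of a regular simplex of size comparable to $\ell$ in $V$, such that
\[
\sum_{i,j}\psi_\ell(q(y_i,y_j))+\sum_i\fint_V\psi_\ell(q(y_i,z))\dd z\le C\ell^{1-n}F(u;V).
\]
Let $A$ be the affine map with $A(y_i)=u(y_i)$. A quadratic form is determined by its values on the edges of a simplex, so $\ell|e(A)|\le C\max q(y_i,y_j)$. The rigid motion $R(z):=A(z)-e(A)(z-y_0)$ then satisfies
\[
|u(z)-R(z)|\le\frac C\ell\max_i\big|(u(z)-R(z))\cdot(z-y_i)\big|\le C\max_iq(y_i,z)+C\max_{i,j}q(y_i,y_j),
\]
and we conclude by \eqref{eq:psi1}.
\end{proof}

\begin{remark}\label{rem:smooth}
If $\HH(J_u\cap V)=0$, the proof works with $t^2/\ell$ in place of $\psi_\ell$. Thus $u\in L^2(V)$, and $u\in H^1(V)$ by slicing and Korn's inequality. A local minimizer then solves $\operatorname{div}\C e(u)=0$ in $V$ and is smooth there.
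\end{remark}

\section{Proof of Theorems \ref{th:eps} and \ref{th:main}}\label{sec:proof}

We fix $\beta:=2\alpha\in(\gamma,\theta)$ and a profile $p_0=(a_0^+,a_0^-,\nu_0)$. Profiles $p$ range in a small neighborhood $P$ of $p_0$, which is reduced finitely many times. The constants $c$, $C$ and those implied by $\lesssim$ depend on $n,\C,g,\beta,p_0$.

\subsection{Main auxiliary steps}

The first step isolates the energy of the main crack as a divergence.

\begin{proposition}[Calibration]\label{prop:cal}
There is $\delta>0$ such that for each $p\in P$ the following holds. There is a field $\Phi_p\colon\R^n\to\R^n$ with $\Phi_p(a^+)-\Phi_p(a^-)=g_p\nu$, which is a sum of $2n+1$ fields $h(z\cdot\xi)\xi$ with $\xi\in\mathbb S^{n-1}$ and $\|h\|_{W^{1,\infty}}\lesssim1$, such that
\[
W_p(z,z',\nu'):=g(|z-z'|)-(\Phi_p(z)-\Phi_p(z'))\cdot\nu'
\]
satisfies $w_p\lesssim W_p\lesssim w_p$. Moreover, with $\tau:=|z-a^+|+|z'-a^-|$,
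\begin{align}
W_p&\le\tfrac12g_p|\nu'-\nu|^2+C(\tau\wedge1),\label{eq:Wup}\\
W_p&\ge\tfrac12g_p|\nu'-\nu|^2+c\tau\qquad\text{if }\tau+|\nu'-\nu|^2<\delta.\label{eq:Wlow}
\end{align}
\end{proposition}

The number $\delta$ may be decreased. We call $K:=\{x\in J_u:d_p(u^+,u^-,\nu_u)<\delta\}$ the \emph{main crack}, and orient it so that $\nu_u$ is close to $\nu$. On $K$ we have $w_p=\tau+|\nu_u-\nu|^2$. On $J_u\setminus K$, the density $w_p$ is comparable to $g(|[u]|)$, because $g$ is bounded. In particular,
\begin{equation}\label{eq:FK}
F(u;A)\lesssim\E_p(u;A)+\HH(K\cap A).
\end{equation}
Define the \emph{defect}
\[
D_p(u;A):=\int_A\C e(u):e(u)\dd x+\int_{J_u\cap A}W_p(u^+,u^-,\nu_u)\dd\HH .
\]
If $\{u\ne\hat u\}\subset\subset A$, the measure $\operatorname{div}(\Phi_p(u)-\Phi_p(\hat u))$ has zero integral over $A$. By \eqref{eq:chain}, a local minimizer therefore satisfies
\begin{equation}\label{eq:Dmin}
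D_p(u;A)\le D_p(\hat u;A)+C\int_A\big(|e(u)|+|e(\hat u)|\big)\dd x .
\end{equation}

The next three statements hold for all $GSBD$ functions of finite energy. A ball $B$ is called \emph{one-phase} if $\fint_B|u-R|\wedge1\le\eps_1$ for some rigid motion $R$. We write $\chi_u$ for the characteristic function of $\{|u-a^+|<|u-a^-|\}$.

\begin{lemma}[One-phase balls]\label{lem:one}
If $\eps_1$ is small enough and $2B$ is one-phase, then $F(u;B)\lesssim\E_p(u;2B)$.
\end{lemma}

We fix such an $\eps_1$, so small that also $\fint_{B(x,\ell)}|U_{x,p}-R|\wedge1\ge2\eps_1$ for all rigid motions $R$. In a ball of small excess that is not one-phase, the main crack behaves like the boundary of a set. The error, which accounts for its holes, is linear in the excess.

\begin{lemma}[Two-phase balls]\label{lem:two}
There are $\Lambda\ge20n$ and $\eps_2>0$ with the following property. If $B=B(x,\ell)$ is not one-phase and $\omega:=\ell^{1-n}\E_p(u;\frac\Lambda2B)\le\eps_2$, then $F(u;B)\gtrsim\ell^{n-1}$ and
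\begin{gather}
\fint_{5nB}\dist(u,\{a^+,a^-\})\wedge1\lesssim\omega,\label{eq:far}\\
\Big|\int\chi_u\nabla\varphi\dd x+\int_K\varphi\,\nu_u\dd\HH\Big|\lesssim\omega\,\ell^{n-1}\big(\|\varphi\|_\infty+\ell\|\nabla\varphi\|_\infty\big)\quad\text{for }\varphi\in C^1_c(5nB),\label{eq:flux}\\
\fint_{4B}|u-U_{y,p}|\wedge1\lesssim\sqrt\omega\quad\text{for some }y\in\R^n.\label{eq:flat}
\end{gather}
\end{lemma}

These two lemmas allow us to join displacements with different cracks.

\begin{proposition}[Gluing]\label{prop:glue}
There is $c_*>0$ such that the following holds. Choose coordinates with $\nu=e_n$, let $0<\sigma\le s\le1$, and put $A:=Q_{s+\sigma}\setminus\overline{Q_s}$. Given $u,\tilde u$ near $\overline{Q_{s+\sigma}}$, there is a $GSBD$ function $\hat u$, equal to $\tilde u$ near $\overline{Q_s}$ and to $u$ outside a compact subset of $Q_{s+\sigma}$, with
\[
\E_p(\hat u;A)\lesssim\E_p(u;A)+\E_p(\tilde u;A)+\frac1\sigma\int_{A\cap\{|x_n|>c_*\sigma\}}\psi_\sigma(|u-\tilde u|)+\frac1{\sigma^{n+1}}\sum_j\Big(\int(\chi_u-\chi_{\tilde u})\zeta_j\Big)^2 .
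\]
Here the $\zeta_j\in C_c(A;[0,1])$ are finitely many functions whose supports have bounded overlap and diameter at most $\sigma$. They do not depend on $u,\tilde u$, and they are dilated together with $A$.
\end{proposition}

From now on $u$ is a local minimizer, except in Subsections \ref{sec:holes} and \ref{sec:glue}. The core of the proof is the following decay estimate.

\begin{proposition}[Decay of the excess]\label{prop:decay}
There are $\rho\in(0,1/4)$, $\eps_{\rm dec}>0$ and $C_{\rm dec}\ge1$ with the following property. Suppose that $B(x,\Lambda r)\subset\Omega$,
\[
|p-p_0|\le\eps_{\rm dec},\qquad X_p(x,r)\le\eta,\qquad r/\eps_{\rm dec}\le\eta\le\eps_{\rm dec}.
\]
For $y\in H_{x,p}\cap B(x,r/4)$ put
\[
X^*(y):=\inf\big\{X_{p^*}(y^*,\rho r):\ r^{-1}|y^*-y|+|p^*-p|\le C_{\rm dec}\sqrt\eta\big\}.
\]
\begin{enumerate}
\item For every $(\rho r/16)$-separated set $Y\subset H_{x,p}\cap B(x,r/4)$, we have $\rho^{n-1}\sum_{y\in Y}X^*(y)\le\rho^\beta\eta$.
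\item If also $\eta\le\eps_{\rm dec}r^\gamma$, then $X^*(y)<\rho^\beta\eta$ for every $y\in H_{x,p}\cap B(x,r/4)$.
\end{enumerate}
\end{proposition}

A simpler version of the same argument applies away from the main crack.

\begin{proposition}[Uncracked balls]\label{prop:int}
There is $\eps_{\rm int}=\eps_{\rm int}(n,\C,g)>0$ such that, if $B(x,r)\subset\Omega$, $r\le\eps_{\rm int}$ and $F(u;B(x,r))\le\eps_{\rm int}r^{n-1+\gamma}$, then $x\notin S$.
\end{proposition}

We deduce the theorems in Subsection \ref{sec:main}. The statements above are then proved, in order, in Subsections \ref{sec:cal}--\ref{sec:int}.

\subsection{Iteration and proof of the main results}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{th:eps}]
Put $r_k:=\rho^kr$ and $\eta_k:=\sqrt{\eps_{\rm reg}}\,r^\gamma\rho^{k\beta}$. We have $r\lesssim X_p(x,r)\le\eps_{\rm reg}r^\gamma$ and $\gamma<\beta<1$. Hence, for small $\eps_{\rm reg}$, the radius $r$ is small and
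\[
r_k/\eps_{\rm dec}\le\eta_k\le\sqrt{\eps_{\rm reg}}\,r_k^\gamma\qquad\text{for all }k\ge0 .
\]

\emph{Step 1: Chains.} Start from $(x^0,p^0):=(x,p)$. Given $(x^k,p^k)$ with $X_{p^k}(x^k,r_k)\le\eta_k$, write $H^k:=H_{x^k,p^k}$. For each $y\in H^k\cap B(x^k,r_k/4)$, Proposition \ref{prop:decay}(2) gives a \emph{successor} $(x^{k+1},p^{k+1})$ with
\[
X_{p^{k+1}}(x^{k+1},r_{k+1})\le\eta_{k+1},\qquad r_k^{-1}|x^{k+1}-y|+|p^{k+1}-p^k|\le C_{\rm dec}\sqrt{\eta_k}.
\]
Since $\sum\sqrt{\eta_k}$ is small, this can be repeated indefinitely. Along any infinite chain of successors, $(x^k,p^k)$ converges to some $(z,\bar p)$, and summing geometric series gives
\begin{equation}\label{eq:limit}
|z-x^k|\le r_k/2,\qquad r_k^{-1}\dist(z,H^k)+|\bar p-p^k|\lesssim\sqrt{\eta_k}.
\end{equation}
By the last term in \eqref{eq:X}, $z$ is a jump point with profile $\bar p$. Choosing the current center as $y$ in all later steps, we see that
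\begin{equation}\label{eq:noholes}
\dist(y,J_u)\lesssim\sqrt{\eta_k}\,r_k\qquad\text{for all }y\in H^k\cap B(x^k,r_k/4).
\end{equation}

\emph{Step 2: There are no other cracks.} Let $z\in S\cap B(x^k,r_k/4)$. If $\dist(z,H^k)>r_{k+1}/16$, then $B(z,r_{k+1}/16)$ is one-phase, and Lemma \ref{lem:one} gives
\[
F\big(u;B(z,r_{k+1}/32)\big)\lesssim\eta_kr_k^{n-1}\le\sqrt{\eps_{\rm reg}}\,r_k^{n-1+\gamma}.
\]
This contradicts Proposition \ref{prop:int}. So the successor associated with the projection of $z$ onto $H^k$ satisfies $z\in B(x^{k+1},r_{k+1}/8)$. Repeating this, we obtain a chain converging to $z$. Thus $z\in J_u$, and \eqref{eq:limit} holds.

\emph{Step 3: The graph.} Let $z,z'\in S':=S\cap B(x,r/8)$ be distinct, and take a chain with $z\in B(x^k,r_k/8)$ for all $k$. Applying Step 2 to $z'$, with the largest $k$ for which $z'\in B(x^k,r_k/4)$, we find
\begin{equation}\label{eq:taylor}
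|(z'-z)\cdot\nu_u(z)|\lesssim\sqrt{\eta_0}\,r^{-\alpha}|z'-z|^{1+\alpha},\qquad|\nu_u(z)-\nu|\lesssim\sqrt{\eta_0}.
\end{equation}
Hence $S'$ is a Lipschitz graph over its orthogonal projection $\pi(S')$ onto $H^0$.

Suppose that some $y\in H^0\cap B(x,r/12)$ is not in $\pi(S')$. By \eqref{eq:noholes}, it has a nearest point $\pi(z)\in\pi(S')$. For large $k$, the plane $H^k$ of the chain converging to $z$ contains a point of $B(x^k,r_k/4)$ whose projection is closer to $y$ than $\pi(z)$ by at least $cr_k$. This contradicts \eqref{eq:noholes}. So the graph is defined on all of $H^0\cap B(x,r/12)$, and \eqref{eq:taylor} shows that it is $C^{1,\alpha}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Proposition \ref{prop:int} and \cite[Theorem 2.56]{AFP}, $\mathcal H^{n-1+\gamma}\res S\lesssim F(u;\cdot)$. Hence $|S|=0$, so $F(u;S\setminus J_u)=0$ and $\mathcal H^{n-1+\gamma}(S\setminus J_u)=0$. As $J_u$ is countably rectifiable, $\mathcal H^{n-1+\gamma}(S)=0$. Smoothness off $S$ follows from Remark \ref{rem:smooth}.

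Let $\Sigma$ be the relatively closed set of points of $S$ that have no neighborhood in which $S=J_u$ is a $C^{1,\alpha}$ graph. For $\HH$-a.e.\ $z\in J_u$ and every $\Lambda$,
\begin{equation}\label{eq:leb}
X_{p(z)}(z,r)\to0\qquad\text{as }r\to0 .
\end{equation}
Indeed, the last two terms of \eqref{eq:X} tend to zero at every jump point, and the bulk part of the first has zero $(n-1)$-density $\HH$-a.e. The surface part is the integral of $(d_{p(z)}/g)\wedge1$ against the finite rectifiable measure $g(|[u]|)\HH\res J_u$, so it is handled by Lebesgue's differentiation theorem.

The points of $\Sigma\cap J_u$ satisfying \eqref{eq:leb} are covered by countably many bounded subsets $\Sigma'$ of the following kind. There are a profile $p_0$ and $r_0>0$ with $\dist(\Sigma',\partial\Omega)>2\Lambda r_0$ and
\begin{equation}\label{eq:unif}
|p(z)-p_0|+X_{p(z)}(z,r)\le\eps'\qquad\text{for }z\in\Sigma',\ r\le r_0,
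\end{equation}
where $\eps'=\eps'(p_0)$ is as small as we wish. For $z\in\Sigma'$ and $r\le r_0$ set
\[
Z(z,r):=r/\eps_{\rm dec}+\inf\{X_p(x,r):\ |x-z|<r/16,\ p\in P\}\lesssim\eps',
\]
and choose an admissible $(x,p)$ with $X_p(x,r)\le Z(z,r)$. For $z'\in\Sigma'\cap B(x,r/4)$, the function $u$ is close in measure on $B(x,r)$ to both $U_{x,p}$ and $U_{z',p(z')}$. If $\eps'$ is small, this forces
\[
|p-p_0|\le\min\{\eps_{\rm reg},\eps_{\rm dec}\},\qquad\dist(z',H_{x,p})\le\rho r/32 .
\]
Since $z\in\Sigma$, Theorem \ref{th:eps} gives
\begin{equation}\label{eq:Zlow}
Z(z,r)\ge\eps_{\rm reg}r^\gamma .
\end{equation}

Let $r_k:=\rho^kr_0$, let $N_k$ be a maximal $(r_k/8)$-separated subset of $\Sigma'$, and put $T_k:=r_k^{n-1}\sum_{z\in N_k}Z(z,r_k)$. By \eqref{eq:unif} and Lemma \ref{lem:two}, $F(u;B(z,r_k/16))\gtrsim r_k^{n-1}$ for $z\in N_k$. Thus $r_k^{n-1}\#N_k\lesssim F(u;\Omega)$.

For $z\in N_k$, apply Proposition \ref{prop:decay}(1) with $\eta=Z(z,r_k)$, taking for $Y$ the projections onto $H_{x,p}$ of the points $z'\in N_{k+1}\cap B(z,r_k/8)$. The centers $y^*$ admitted there lie within $r_{k+1}/16$ of the corresponding $z'$. Summing over $z$, we obtain
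\[
T_{k+1}\le\rho^\beta T_k+CF(u;\Omega)\,r_{k+1}.
\]
Hence $T_k=O(r_k^\beta)$. By \eqref{eq:Zlow}, $\#N_k=O(r_k^{-(n-1)+\beta-\gamma})$. So $\Sigma'$ has dimension at most $n-1-(\beta-\gamma)$, and $\HH(\Sigma\cap J_u)=0$.
\end{proof}

\subsection{The calibration}\label{sec:cal}

\begin{proof}[Proof of Proposition \ref{prop:cal}]
Write $a=a^+-a^-$, $[\Phi]=\Phi(z)-\Phi(z')$, and $G(\Phi):=g(|z-z'|)-|[\Phi]|$. We construct $\Phi_p$ so that
\begin{equation}\label{eq:G}
G(\Phi_p)\gtrsim\min\big\{g(|z-z'|),\ |z-a^+|+|z'-a^-|,\ |z'-a^+|+|z-a^-|\big\}.
\end{equation}

\emph{Step 1: A first field.} Let $\hat a:=(a_0^+-a_0^-)/|a_0^+-a_0^-|$. There are an orthonormal basis $(\xi_i)$ and signs $s_i$ with
\[
\hat a\cdot\xi_i>0\quad\text{for all }i,\qquad\nu_0=\sum_is_i(\hat a\cdot\xi_i)\xi_i .
\]
This is clear if $\nu_0=\pm\hat a$. Otherwise take $\xi_1$ parallel to $\hat a-\nu_0$, $s_1=-1$, and $s_i=1$ for $i>1$. The projection of $\hat a$ onto $\xi_1^\perp$ is $(\hat a+\nu_0)/2\ne0$, so a suitable basis of $\xi_1^\perp$ exists.

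For $p\in P$ put $m:=(a^++a^-)/2$ and $l_i:=a\cdot\xi_i/2>0$. Let $h_i$ be the odd function with $h_i(t)=(l_i-|t-l_i|)_+$ for $t\ge0$, and define
\[
\Phi^0(z):=\frac{g_p}{|a|}\sum_is_i\,h_i\big((z-m)\cdot\xi_i\big)\xi_i .
\]
The number $q:=|a|\,|[\Phi^0]|/g_p$ satisfies $q\le\min\{|z-z'|,|a|\}$. By concavity, $G(\Phi^0)\ge g(q)-qg_p/|a|\ge0$.

We have $q=|a|$ only at the pairs $(v,\bar v)$ of opposite vertices of the box $m+\sum_i[-l_i,l_i]\xi_i$. Near such a pair, $|a|-q\gtrsim|z-v|+|z'-\bar v|$. The function $t\mapsto g(t)-tg_p/|a|$ is concave, positive on $(0,|a|)$ and zero at $|a|$. Therefore $G(\Phi^0)\gtrsim|z-v|+|z'-\bar v|$ near $(v,\bar v)$. Outside any fixed neighborhood of these pairs, $q\le|a|-c$. As $g(t)/t$ is strictly decreasing, there we have $|[\Phi^0]|\le(1-c)g(q)$, and so $G(\Phi^0)\gtrsim g(|z-z'|)$.

\emph{Step 2: Removing the other diagonals.} Choose $\xi\in\mathbb S^{n-1}$ such that, for $p=p_0$, the numbers $v\cdot\xi$ are distinct and $\Phi^0(v)\cdot\xi\ne0$ for all vertices $v$. Still for $p=p_0$, choose $h\in C_c^\infty(\R)$ vanishing near $a_0^\pm\cdot\xi$ and equal to $-\Phi^0(v)\cdot\xi$ near $v\cdot\xi$ for every other vertex. For $p\in P$ put $\Phi^1(z):=\Phi^0(z)+\kappa h(z\cdot\xi)\xi$, with $\kappa>0$ small.

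Nothing changes near $(a^+,a^-)$ and $(a^-,a^+)$. Near any other pair $(v,\bar v)$, the identity $\Phi^0(\bar v)=-\Phi^0(v)$ gives $([\Phi^0]\cdot\xi)\,[h]\le-c$, and hence $G(\Phi^1)\ge c\kappa$. Elsewhere $G$ changes by at most $C\kappa g(|z-z'|)$. So \eqref{eq:G} holds for $\Phi^1$.

\emph{Step 3: Adjusting the normal.} The vector $q_0:=\Phi^1(a^+)-\Phi^1(a^-)$ has length $g_p$, and $b:=g_p\nu-q_0$ tends to zero as $p\to p_0$. Fix bounded Lipschitz functions $k_i$, equal to $0$ near $a_0^-\cdot\xi_i$ and to $1$ near $a_0^+\cdot\xi_i$, and set
\[
\Phi_p(z):=\Phi^1(z)+\sum_i(b\cdot\xi_i)\,k_i(z\cdot\xi_i)\,\xi_i .
\]
Then $\Phi_p(a^+)-\Phi_p(a^-)=g_p\nu$. Near $(a^+,a^-)$ we have $[\Phi_p]=[\Phi^1]+b$. The function $y\mapsto|y+b|-|y|$ vanishes at $q_0$ and has gradient $O(|b|)$ near $q_0$, so $G$ changes by $O(|b|\tau)$. The same applies near $(a^-,a^+)$, and elsewhere $G$ changes by $O(|b|g(|z-z'|))$. Thus \eqref{eq:G} holds if $P$ is small.

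\emph{Step 4: Conclusion.} For small $\tau$ we have $[\Phi_p]=g_p\nu+O(\tau)$, and therefore
\[
W_p=\big(g(|z-z'|)-[\Phi_p]\cdot\nu\big)+\tfrac12g_p|\nu'-\nu|^2+O(\tau|\nu'-\nu|).
\]
The first term lies between $c\tau$ and $C\tau$, by \eqref{eq:G} and because $g$ is Lipschitz near $|a|$. Also $G(\Phi_p)\le W_p\le2g(|z-z'|)$ everywhere. This gives \eqref{eq:Wup} and \eqref{eq:Wlow}. It also shows that $W_p\gtrsim g(|z-z'|)$ on $\{d_p\ge\delta\}$, so $W_p$ and $w_p$ are comparable.
\end{proof}

\subsection{Holes in the main crack}\label{sec:holes}

Fix an open spherical cap $\Xi$, with center $\xi_0$, on which $\xi\cdot\nu_0\ge3/4$ and $|\xi\cdot(a_0^+-a_0^-)|\ge c_1>0$. We take $\delta$ and $P$ so small that, on $K$, we have $\xi\cdot\nu_u\ge1/2$ for $\xi\in\Xi$ and $|u^\pm-a_0^\pm|\le c_1/8$.

Let $B'$ be a ball of radius $\ell'$. For a line $L$ with direction $\xi\in\Xi$, put
\[
m(L):=\int_{L\cap B'}|e(u)|+\sum_{L\cap B'\cap J_u}w_p,\qquad\text{so that}\qquad\int m(L)\dd L\le\E_p(u;B').
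\]
The integral is over the lines parallel to $\xi$. At each point of $L\cap K$, the function $u\cdot\xi$ jumps from near $a^-\cdot\xi$ to near $a^+\cdot\xi$. Between two such points it must return, which contributes at least $c$ to $m(L)$ since $w_p\gtrsim|[u]|\wedge1$ off $K$. Hence, for almost every $L$,
\begin{equation}\label{eq:count}
\#(L\cap B'\cap K)\le1+Cm(L).
\end{equation}
If $m(L)\le c$, the variation of $u\cdot\xi$ on $(L\cap B')\setminus K$ is at most $Cm(L)$. Consequently, for $y\in L\cap B'\cap K$ and almost every $z\in L\cap B'$ with $\pm(z-y)\cdot\xi>0$,
\begin{equation}\label{eq:line}
|(u(z)-a^\pm)\cdot\xi|\wedge1\lesssim m(L)\wedge1 .
\end{equation}
By the area formula and \eqref{eq:count}, the integral of the right-hand side over $y\in K\cap B'$ is at most $C\E_p(u;B')$. Integrating also in $z$ and $\xi$, and writing $\Gamma:=(0,\infty)\,\Xi$, we obtain
\begin{equation}\label{eq:vis}
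\int_{K\cap B'}\sum_\pm\int_{B'\cap(y\pm\Gamma)}\Big|(u(z)-a^\pm)\cdot\frac{z-y}{|z-y|}\Big|\wedge1\dd z\dd\HH(y)\lesssim(\ell')^n\,\E_p(u;B').
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:one}]
Take $B'=2B$, and let $\ell$ be the radius of $B$. A rigid motion satisfies $R(y+s\xi)\cdot\xi=R(y-s\xi)\cdot\xi$. So, for $y\in B$, $\xi\in\Xi$ and $0<s<\ell$,
\[
c\le\sum_\pm|(u(y\pm s\xi)-a^\pm)\cdot\xi|\wedge1+\sum_\pm|(u-R)(y\pm s\xi)|\wedge1 .
\]
Thus the sum of the inner integrals in \eqref{eq:vis} is at least $(c-C\eps_1)\ell^n$ for every $y\in B$. For small $\eps_1$ we get $\HH(K\cap B)\lesssim\E_p(u;2B)$, and \eqref{eq:FK} concludes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:two}]
Note that $\ell\lesssim\omega$. As $B$ is not one-phase, Lemma \ref{lem:korn} and \eqref{eq:psi2} give $F(u;B)\gtrsim\ell^{n-1}$. We rescale the space variable so that $B=B(0,1)$. Then $\HH(K\cap B)\ge c$ by \eqref{eq:FK}.

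Let $T^\pm:=B(\pm\lambda\xi_0,10n)$, where $\lambda\ge20n$ is so large that $T^\pm\subset y\pm\Gamma$ for all $y\in B$. Put $\Lambda:=2(\lambda+10n)$ and $B':=\frac\Lambda2B$.

\emph{Step 1: The values above and below the crack.} Fix $z\in T^+$, a unit vector $b$ and a small $\kappa>0$. Consider the slab $V:=\{y\in B:|b\cdot(z-y)|\le\kappa\}$. If it contains a point $y_0$, the direction $\xi\in\Xi$ of $z-y_0$ satisfies $|b\cdot\xi|\le\kappa$. The projection of $V$ along $\xi$ then has measure at most $C\kappa$, and \eqref{eq:count} yields $\HH(K\cap V)\lesssim\kappa+\omega$. For $\kappa$ and $\eps_2$ small, half of $K\cap B$ therefore lies outside $V$. We apply this with $b$ parallel to $u(z)-a^+$, argue likewise in $T^-$, and deduce from \eqref{eq:vis} that
\begin{equation}\label{eq:T}
\sum_\pm\int_{T^\pm}|u-a^\pm|\wedge1\lesssim\omega .
\end{equation}

\emph{Step 2: Proof of \eqref{eq:far}.} Fix $\xi_1,\dots,\xi_{2n-1}\in\Xi$, any $n$ of them independent. We take them so close to $\xi_0$ that every line through $5nB$ with direction $\xi_i$ meets each of $T^\pm$ in length at least $1$. For such a line put
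\[
m'(L):=m(L)+\sum_\pm\int_{L\cap T^\pm}|u-a^\pm|\wedge1 .
\]
By \eqref{eq:T}, $\int m'(L)\dd L\lesssim\omega$. If $m'(L)\le c$, then $L\cap B'$ meets $K$, since otherwise $u\cdot\xi_i$ would be almost constant on it. With \eqref{eq:line}, we get in every case
\[
\dist\big(u\cdot\xi_i,\{a^+\cdot\xi_i,a^-\cdot\xi_i\}\big)\wedge1\lesssim m'(L)\qquad\text{on }L\cap B'.
\]
For any $z\in\R^n$, at least $n$ of the $2n-1$ distances $\dist(z\cdot\xi_i,\{a^\pm\cdot\xi_i\})$ are attained with the same sign. So $\dist(z,\{a^+,a^-\})$ is bounded by a constant times their sum, and \eqref{eq:far} follows.

\emph{Step 3: Proof of \eqref{eq:flux}.} For $i\le n$, let $\chi_i:=h_i(u\cdot\xi_i)$, where $h_i$ is bounded and Lipschitz with $h_i(a^-\cdot\xi_i)=0$ and $h_i(a^+\cdot\xi_i)=1$. By \eqref{eq:far} and \eqref{eq:chain},
\begin{equation}\label{eq:chii}
\|\chi_i-\chi_u\|_{L^1(5nB)}+\big|\partial_{\xi_i}\chi_i-(\xi_i\cdot\nu_u)\HH\res K\big|(5nB)\lesssim\omega .
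\end{equation}
Since $\xi_1,\dots,\xi_n$ form a basis, this gives \eqref{eq:flux}.

\emph{Step 4: Proof of \eqref{eq:flat}.} Take coordinates with $\nu=e_n$, and let $\bar\chi$ be the mollification of $\chi_u$ at scale $\sqrt\omega$. By \eqref{eq:count}, $\HH(K\cap5nB)\lesssim1$. Translating along one $\xi_i$ at a time and using \eqref{eq:chii}, we get $\|\bar\chi-\chi_u\|_{L^1(Q_4)}\lesssim\sqrt\omega$. By the Cauchy--Schwarz inequality, $\int_{K\cap5nB}|\nu_u-e_n|\lesssim\sqrt\omega$. Mollifying \eqref{eq:chii}, we therefore find
\[
\int_{Q_4}\Big(\sum_{i<n}|\partial_i\bar\chi|+(\partial_n\bar\chi)_-\Big)\lesssim\sqrt\omega .
\]
By the Poincar\'e inequality on horizontal slices, there is a nondecreasing function $\phi$ with $\|\chi_u-\phi(x_n)\|_{L^1(Q_4)}\lesssim\sqrt\omega$. As $\chi_u$ takes only the values $0$ and $1$, we may replace $\phi$ by the characteristic function of $\{\phi>1/2\}$, losing a factor $2$. Together with \eqref{eq:far}, this is \eqref{eq:flat}.
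\end{proof}

\begin{corollary}[Local models]\label{cor:model}
Let $\nu=e_n$ and $B=B(x,\ell)$, and suppose that $\omega:=\ell^{1-n}\E_p(u;\Lambda B)$ is small enough. There are $t\in[-\infty,\infty)$ and rigid motions $R^\pm$ such that the function $M$, equal to $R^\pm$ on $\{\pm(y_n-t)>0\}$, satisfies
\begin{equation}\label{eq:model}
\fint_B|u-M|\wedge1\lesssim\sqrt\omega,\qquad\ell^{-n}\int_{B\cap\{|y_n-t|>\ell/100\}}\psi_\ell(|u-M|)\lesssim\omega .
\end{equation}
If $t$ is finite, then $\|R^\pm-a^\pm\|_{L^\infty(B)}\lesssim\omega$ and $F(u;2B)\gtrsim\ell^{n-1}$.
\end{corollary}

\begin{proof}
If $2B$ is one-phase, take $t=-\infty$ and use Lemmas \ref{lem:one} and \ref{lem:korn} together with \eqref{eq:psi2}.

Otherwise apply Lemma \ref{lem:two} to $2B$, and let $\{y_n=t\}$ be the plane given by \eqref{eq:flat}. It meets $2B$, because $2B$ is not one-phase. The convex sets $V^\pm:=4B\cap\{\pm(y_n-t)>\ell/100\}$ are covered by a bounded number of balls of radius $\ell/200$ whose doubles are one-phase. Hence $F(u;V^\pm)\lesssim\omega\ell^{n-1}$, and Lemma \ref{lem:korn} gives rigid motions $R^\pm$ satisfying the second estimate in \eqref{eq:model}. By \eqref{eq:psi2}, \eqref{eq:far}, \eqref{eq:flat} and Chebyshev's inequality, $|u-R^\pm|+|u-a^\pm|\lesssim\omega$ on half of $V^\pm$. So $\|R^\pm-a^\pm\|_{L^\infty(B)}\lesssim\omega$ by \eqref{eq:affine}, and the first estimate follows from \eqref{eq:flat}.
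\end{proof}

\subsection{Gluing}\label{sec:glue}

\begin{proof}[Proof of Proposition \ref{prop:glue}]
\emph{Step 1: Whitney cubes.} Decompose $A$ into closed cubes $Q$ with centers $x_Q$ and diameters $d_Q$ comparable to $\dist(Q,\partial A)$. We require that the diameters of touching cubes differ by a factor of at most $2$. With $B_Q:=B(x_Q,100d_Q)$, we also require that the balls $2\Lambda B_Q$ lie in $A$, so that the balls $\Lambda B_Q$ have bounded overlap. Write $Q'\sim Q$ if $Q'\cap Q\ne\emptyset$. Let $(\varphi_Q)$ be a smooth partition of unity with $|\nabla\varphi_Q|\lesssim1/d_Q$, such that $\varphi_{Q'}$ vanishes on $Q$ unless $Q'\sim Q$.

Put $u_Q:=\tilde u$ if $x_Q\in Q_{s+\sigma/2}$, and $u_Q:=u$ otherwise. Call $Q$ \emph{mixed} if both choices occur among the cubes $Q'\sim Q$. There are finitely many mixed cubes, and their diameters are comparable to $\sigma$. For each of them fix $\zeta_Q\in C_c(B(x_Q,48d_Q);[0,1])$ equal to $1$ on $B(x_Q,30d_Q)$. Define
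\[
\omega_Q:=d_Q^{1-n}\sum_{Q'\sim Q}\E_p(u_{Q'};\Lambda B_{Q'})+\bigg[\frac1{\sigma^n}\int_{B_Q\cap\{|x_n|>c_*\sigma\}}\psi_\sigma(|u-\tilde u|)+\Big(\frac1{\sigma^n}\int(\chi_u-\chi_{\tilde u})\zeta_Q\Big)^2\bigg],
\]
where the bracket is present only for mixed cubes. It suffices to find $\hat u$ with $\E_p(\hat u;A)\lesssim\sum_Q\omega_Qd_Q^{n-1}$.

Call $Q$ \emph{good} if $\omega_Q$ is below a small constant, and \emph{bad} otherwise. If $Q$ is good, Corollary \ref{cor:model} gives a model $(M_{Q'},R_{Q'}^\pm,t_{Q'})$ for $u_{Q'}$ on $B_{Q'}$, for every $Q'\sim Q$. We fix one model per cube. A good cube is \emph{central} if its plane $\{x_n=t_Q\}$ is within $10d_Q$ of $x_Q$.

\emph{Step 2: Neighboring models are close.} Let $Q$ be good, $Q'\sim Q$ and $d:=d_Q$. Both $B_Q$ and $B_{Q'}$ contain $B:=B(x_Q,48d)$. By \eqref{eq:model} and \eqref{eq:psi2},
\begin{equation}\label{eq:MM}
\fint_B|M_Q-M_{Q'}|\wedge1\lesssim\sqrt{\omega_Q}+c_*,
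\end{equation}
and the term $c_*$ is needed only if $Q$ is mixed. We take $c_*$ small.

Suppose that one of the two planes meets $B(x_Q,20d)$. The corresponding model is close to a step, so by \eqref{eq:MM} the other one is not a single rigid motion. Thus $t_Q$ and $t_{Q'}$ are both finite. We claim that
\begin{equation}\label{eq:close1}
|t_Q-t_{Q'}|\lesssim\sqrt{\omega_Q}\,d,\qquad\psi_d\big(\|R_Q^\pm-R_{Q'}^\pm\|_{L^\infty(Q)}\big)\lesssim\omega_Q .
\end{equation}
If $Q$ is not mixed, the first bound follows from \eqref{eq:MM}. If $Q$ is mixed, \eqref{eq:model} and the definition of $\omega_Q$ give
\[
\Big|\int\big(\mathbf 1_{\{x_n>t_Q\}}-\mathbf 1_{\{x_n>t_{Q'}\}}\big)\zeta_Q\Big|\lesssim\sqrt{\omega_Q}\,d^n,
\]
and the integrand has constant sign. For the second bound, use \eqref{eq:model} and \eqref{eq:affine} on $B\cap\{\pm(x_n-t_Q)>3d\}$, with the thin strip $\{|x_n|\le c_*\sigma\}$ removed if $Q$ is mixed.

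If $Q$ is not central, \eqref{eq:close1} shows that no plane $\{x_n=t_{Q'}\}$ with $Q'\sim Q$ meets $B(x_Q,9d)$. The same argument on $B(x_Q,2d)$ then gives
\begin{equation}\label{eq:close2}
\psi_d\big(\|M_Q-M_{Q'}\|_{L^\infty(Q)}\big)\lesssim\omega_Q .
\end{equation}
Let $\Delta_Q$ be the largest of the norms in \eqref{eq:close1} if $Q$ is central, and in \eqref{eq:close2} otherwise. By \eqref{eq:psi3},
\begin{equation}\label{eq:Delta}
\Delta_Q^2\lesssim d\,\omega_Q\quad\text{if }\omega_Q\le d^\gamma,\qquad\qquad\Delta_Q^\theta\lesssim\omega_Q\quad\text{if }\omega_Q>d^\gamma .
\end{equation}

\emph{Step 3: Interpolation.} On a central cube put $T:=\sum\varphi_{Q'}t_{Q'}$, and $I:=\sum\varphi_{Q'}R_{Q'}^\pm$ on $\{\pm(x_n-T)>0\}$. On the other good cubes put $I:=\sum\varphi_{Q'}M_{Q'}$. The two formulas agree on common faces, since there all the relevant planes lie on the same side. We define a function $w$ on each cube $Q$ as follows.
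\begin{itemize}
\item If $Q$ is good and $\omega_Q\le d_Q^\gamma$, then $w:=I$.
\item If $Q$ is good and $\omega_Q>d_Q^\gamma$, then $w$ is given by the formula for $I$ with $R_{Q'}^\pm$, $M_{Q'}$ replaced by $R_Q^\pm$, $M_Q$, and with the same $T$.
\item If $Q$ is bad, then $w:=0$.
\end{itemize}
In the first case $|e(w)|\lesssim\Delta_Q/d_Q$. In the second, $e(w)=0$ and $|w-I|\le\Delta_Q$, so the jumps created on $\partial Q$ cost at most $C\Delta_Q^\theta d_Q^{n-1}$. In the third, they cost at most $Cd_Q^{n-1}$. By \eqref{eq:Delta}, the contribution to $\E_p$ is at most $C\omega_Qd_Q^{n-1}$ in each case.

It remains to consider the interface $\{x_n=T\}$ in a central cube. As $|\nabla T|\lesssim\sqrt{\omega_Q}$, it is a graph whose normal is within $C\sqrt{\omega_Q}$ of $e_n$, and the traces of $w$ on it are within $C\omega_Q$ of $a^\pm$. So $w_p\lesssim\omega_Q$ there. Altogether, $\E_p(w;A)\lesssim\sum_Q\omega_Qd_Q^{n-1}$.

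\emph{Step 4: Matching near $\partial A$.} For every cube,
\[
\fint_Qg(|w-u_Q|)\lesssim\omega_Q+d_Q^\gamma+d_Q^{1-n}F(u_Q;2B_Q).
\]
For bad or central cubes this holds because the right-hand side is at least $c$. For the others it follows from \eqref{eq:psi2}, \eqref{eq:model} and \eqref{eq:close2}. Write $u^*=u_Q$ on $Q$, and let $N_\varrho$ be the set of points of $A$ whose distance from $\partial A$ in the maximum norm lies in $(\varrho,2\varrho)$. Summing over the cubes that meet $N_\varrho$, we see that
\[
\frac1\varrho\int_{N_\varrho}g(|w-u^*|)\to0\qquad\text{as }\varrho\to0,
\]
because the energies of $u$ and $\tilde u$ in $\{x\in A:\dist(x,\partial A)<C\varrho\}$ tend to zero. By Fubini's theorem, there are $s<s_1<s_2<s+\sigma$ such that switching from $\tilde u$ to $w$ across $\partial Q_{s_1}$, and from $w$ to $u$ across $\partial Q_{s_2}$, costs less than $|A|\le\E_p(u;A)$. The resulting function $\hat u$ involves only finitely many cubes. It therefore belongs to $GSBD$ and has the required properties.
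\end{proof}

\subsection{Decay of the excess}\label{sec:decay}

\begin{proof}[Proof of Proposition \ref{prop:decay}]
The constants $\rho$ and $C_{\rm dec}$ are chosen in Step 6, and constants implied by $\lesssim$ do not depend on them. Suppose that no $\eps_{\rm dec}$ works. Then there are local minimizers $u_k$ and data $x_k$, $r_k$, $p_k=(a_k^+,a_k^-,\nu_k)$, $\eta_k$ with
\[
p_k\to p_0,\qquad X_{p_k}(x_k,r_k)\le\eta_k\to0,\qquad r_k/\eta_k\to0,
\]
such that either (1) fails for all $k$, or $\eta_k/r_k^\gamma\to0$ and (2) fails for all $k$.

We use orthonormal coordinates in which $x_k=0$ and $\nu_k=e_n$. The elasticity tensor then depends on $k$ but converges, and we do not record this dependence. We rescale the space variable by $r_k$, keeping the names of the functions. We denote by $D_k$, $\E_k$, $F_k$ the original set functions $D_{p_k}$, $\E_{p_k}$, $F$, divided by $\eta_kr_k^{n-1}$ and read in the new variable. We also put
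\[
\Psi_{k,\ell}:=\eta_k^{-1}\psi_{\ell r_k},\qquad\Pi:=\{x_n=0\},\qquad g_0:=g_{p_0}.
\]
We pass to subsequences freely. The measures $D_k(u_k;\cdot)$ converge weakly$^*$ in $B(0,\Lambda)$ to a measure $D$ of mass at most $C$. Every limit of $\E_k(u_k;\cdot)$ is at most $CD$, since $r_k/\eta_k\to0$.

\emph{Step 1: Estimates away from $\Pi$.} Let $B$ be a ball of radius $\ell\le1$ with $2\overline B\subset B(0,\Lambda)\cap\{\pm x_n>0\}$. For large $k$ the ball $2B$ is one-phase. By Lemmas \ref{lem:one} and \ref{lem:korn}, $F_k(u_k;B)\lesssim1$, and there are rigid motions $R_{k,B}$ with
\begin{equation}\label{eq:RkB}
\limsup_k\fint_B\Psi_{k,\ell}(|u_k-R_{k,B}|)\lesssim\ell^{1-n}D(2\overline B).
\end{equation}
Join $B$ to $B(\pm e_n/2,1/8)$ by a finite chain of overlapping balls. By \eqref{eq:X}, \eqref{eq:affine} and \eqref{eq:psi3},
\begin{equation}\label{eq:Ra}
\|R_{k,B}-a_k^\pm\|_{L^\infty(B)}\le C_B\max\{\sqrt{r_k\eta_k},\eta_k^{1/\theta}\}=o(\eta_k).
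\end{equation}
Cover a compact set $V\subset B(0,\Lambda)\cap\{\pm x_n>0\}$ by such balls of radius $\ell$. From \eqref{eq:psi2}, \eqref{eq:RkB} and \eqref{eq:Ra} we get $\limsup_k\eta_k^{-1}\int_V|u_k-a_k^\pm|\wedge1\lesssim\ell$. Since $\ell$ is arbitrary,
\begin{equation}\label{eq:L1}
\int_V|u_k-a_k^\pm|\wedge1=o(\eta_k).
\end{equation}

Next we compare $u_k$ with constants. Let $y\in Q_1$ with $\pm y_n\ge3\ell$. Put $\ell_j:=(5/4)^j\ell$ and $B_j:=B(y\pm3(\ell_j-\ell)e_n,\ell_j)$ for $0\le j\le J$, where $J$ is the last index with $\ell_J\le1$. Let $R_j:=R_{k,B_j}$, $R_{J+1}:=a_k^\pm$ and $\Delta_j:=\|R_j-R_{j+1}\|_{L^\infty(B_j)}$, which tends to zero with $k$ by \eqref{eq:Ra}. Consecutive balls overlap in a fixed fraction of their volume. So for $j<J$, $\Psi_{k,\ell_j}(\Delta_j)$ is controlled by \eqref{eq:RkB} for $B_j$ and $B_{j+1}$, while $\Psi_{k,\ell_J}(\Delta_J)\lesssim1$. Also,
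\[
\ell|\nabla R_0|\lesssim\sum_{j\le J}(\ell/\ell_j)\Delta_j .
\]
By both inequalities in \eqref{eq:psi1}, the constants $b_k:=R_0(y)=a_k^\pm+o(\eta_k)$ satisfy
\begin{equation}\label{eq:osc}
\limsup_k\fint_{B(y,\ell)}\Psi_{k,\ell}(|u_k-b_k|)\lesssim|\log\ell|^2\Big(\ell^\theta+\sum_{j\le J}\Big(\frac\ell{\ell_j}\Big)^\theta\ell_j^{1-n}D\big(B(y,6\ell_j)\setminus\Pi\big)\Big).
\end{equation}
Apply this with $\ell=2h$, and sum over a maximal $h$-separated set of points $y\in Q_1\cap\{\pm y_n>6h\}$. Since $h^n\sum_yD(B(y,6\ell_j))\lesssim\ell_j^n$, we obtain the translation estimate
\begin{equation}\label{eq:transl}
\limsup_k\int_{Q_1\cap\{\pm x_n>6h\}}\Psi_{k,h}\big(|u_k(x\pm he_n)-u_k(x)|\big)\dd x\lesssim h^\theta|\log h|^2 .
\end{equation}

\emph{Step 2: The height function.} Let $\kappa_k$ be the restriction of $\HH$ to the rescaled main crack, and let $\vartheta_k:=(\nu_{u_k}-e_n)/\sqrt{\eta_k}$. Then $\int|\vartheta_k|^2\dd\kappa_k\lesssim1$. Lemma \ref{lem:two} applies to the unit ball. The $n$-th component of \eqref{eq:flux} gives $\kappa_k\rightharpoonup\HH\res\Pi$ in $Q_1$. Hence $\vartheta_k\kappa_k\rightharpoonup\vartheta\,\HH\res\Pi$ for some $\vartheta\in L^2$, and the limit of $|\vartheta_k|^2\kappa_k$ is at least $|\vartheta|^2\HH\res\Pi$. Moreover $\vartheta\cdot e_n=0$, because $\vartheta_k\cdot e_n=-\frac12\sqrt{\eta_k}|\vartheta_k|^2$.

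The functions $(\mathbf 1_{\{x_n>0\}}-\chi_{u_k})/\sqrt{\eta_k}$ are bounded in $L^1(Q_1)$. They converge weakly$^*$ to a measure, which is concentrated on $\Pi$ by \eqref{eq:L1}. By \eqref{eq:flux}, its derivative in $x_i$ is $-(\vartheta\cdot e_i)\HH\res\Pi$ for $i<n$. So this measure is $f\,\HH\res\Pi$, where $\|f\|_{H^1(\Pi\cap Q_1)}\lesssim1$ and $\vartheta=(-\nabla f,0)$. By \eqref{eq:Wlow},
\[
\mu:=D-\tfrac12g_0|\nabla f|^2\,\HH\res\Pi\ \ge\ 0\qquad\text{in }Q_1 .
\]
More precisely, let $\tau_k:=|u_k^+-a_k^+|+|u_k^--a_k^-|$. Then \eqref{eq:Wlow} shows that the nonnegative measures $\lim\eta_k^{-1}\tau_k\kappa_k$ and $\lim|\vartheta_k|^2\kappa_k-|\vartheta|^2\HH\res\Pi$ are at most $C\mu$. Expanding the square, we obtain for every $b\in\R^n$
\begin{equation}\label{eq:tilt}
\lim_k\big(|\vartheta_k-b|^2+\eta_k^{-1}\tau_k\big)\kappa_k\le|\vartheta-b|^2\,\HH\res\Pi+C\mu .
\end{equation}

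\emph{Step 3: A comparison inequality.} Let $\tilde f\in C^\infty(\R^{n-1})$, and write $x=(x',x_n)$. We shall use functions of the form
\[
\tilde u_k:=\tilde u_k^\pm\quad\text{on }\{\pm(x_n-\sqrt{\eta_k}\,\tilde f(x'))>0\}.
\]
In each case, $\tilde u_k^\pm$ will have bounded $F_k$ on its side of the graph. The integrals of $|\tilde u_k^\pm-a_k^\pm|\wedge1$ over that side, and of its trace over the graph, will be $o(\eta_k)$ in $Q_1$. Then $(\chi_{u_k}-\chi_{\tilde u_k})/\sqrt{\eta_k}\rightharpoonup(\tilde f-f)\HH\res\Pi$. By \eqref{eq:Wup}, the graph contributes at most $\frac12g_0|\nabla\tilde f|^2\HH\res\Pi$ to the limit of $D_k(\tilde u_k;\cdot)$. Let $\tilde D$ be the limit of the remaining part of $D_k(\tilde u_k;\cdot)$.

For $s\in(1/2,3/4)$ and small $\sigma$, glue $\tilde u_k$ to $u_k$ across $A=Q_{s+\sigma}\setminus\overline{Q_s}$ by Proposition \ref{prop:glue}, and use \eqref{eq:Dmin}. After normalization, the last term of \eqref{eq:Dmin} is $O(\sqrt{r_k/\eta_k})$ by the Cauchy--Schwarz inequality. In the limit,
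\begin{multline}\label{eq:comp}
D(Q_s)\le\tilde D(\overline{Q_s})+\frac{g_0}2\int_{\Pi\cap Q_s}|\nabla\tilde f|^2+C(D+\tilde D)(\overline A)+C\int_{\Pi\cap A}\Big(|\nabla\tilde f|^2+\frac{|f-\tilde f|^2}{\sigma^2}\Big)\\
+\frac C\sigma\liminf_k\int_{A\cap\{|x_n|>c_*\sigma\}}\Psi_{k,\sigma}(|u_k-\tilde u_k|).
\end{multline}

\emph{Step 4: Removing a layer.} Take $\tilde u_k^\pm(x):=u_k(x\pm he_n)$ and $\sigma:=6h/c_*$, with $h$ small. By \eqref{eq:L1} and Fubini's theorem, the requirements of Step 3 hold along a subsequence for almost every $h$. The defect is invariant under translations, so
\[
\tilde D(\overline{Q_s})\le D\big(\overline{Q_{s+h}}\cap\{|x_n|\ge h/2\}\big),\qquad\tilde D(\overline A)\le2D\big(Q_{s+3\sigma}\setminus Q_{s-3\sigma}\big).
\]
We insert this in \eqref{eq:comp} and average over $s\in(1/2,3/4)$. A given point lies in $Q_{s+3\sigma}\setminus Q_{s-3\sigma}$ only for $s$ in an interval of length $6\sigma$. Hence the $D$-measure of this set has average $O(h)$. For the same reason, Fatou's lemma and \eqref{eq:transl} bound the average of the last term of \eqref{eq:comp} by $Ch^\theta|\log h|^2$.

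Now let $\tilde f\to f+\phi$ in $H^1$ along a sequence, where $\phi\in C_c^\infty(\Pi\cap Q_{1/2})$. For almost every small $h$ we obtain
\[
\mu\big(Q_{1/2}\cap\{|x_n|<h/2\}\big)\le\frac{g_0}2\int_{\Pi\cap Q_{1/2}}\big(|\nabla(f+\phi)|^2-|\nabla f|^2\big)+Ch^\theta|\log h|^2 .
\]
Letting $h\to0$ shows that $f$ is harmonic in $\Pi\cap Q_{1/2}$. Taking $\phi=0$ and using monotonicity in $h$, we get
\begin{equation}\label{eq:strip}
\mu\big(Q_{1/2}\cap\{|x_n|<t\}\big)\lesssim t^\theta|\log t|^2\qquad\text{for }0<t\le1/4 .
\end{equation}

\emph{Step 5: The elastic regime.} In this step we assume $\eta_k/r_k^\gamma\to0$, and we show that
\begin{equation}\label{eq:bounded}
\mu\le C\mathcal L^n\qquad\text{in }Q_{1/2}.
\end{equation}
Put $m_k:=\sqrt{r_k\eta_k}=o(\eta_k)$, and $v_k:=(u_k-a_k^\pm)/m_k$ on $Q_1\cap\{\pm x_n>0\}$. Then the bulk part of $D_k$ is $\C e(v_k):e(v_k)$, and
\[
\Psi_{k,\ell}(m_kt)=\min\{t^2/\ell,\ \lambda_kt^\theta,\ 1/\eta_k\},\qquad\lambda_k:=(r_k^\gamma/\eta_k)^{1-\theta/2}\to\infty .
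\]

Let $V\subset Q_1\setminus\Pi$ be compact. For small dyadic $\ell$, cover $V$ by a grid of cubes, each inscribed in a ball $B$ of radius $\ell$. By \eqref{eq:Ra}, the piecewise rigid functions $(R_{k,B}-a_k^\pm)/m_k$ are bounded in $k$, so they converge to some $v^\ell$. By \eqref{eq:RkB},
\[
\limsup_k\int_V\Psi_{k,\ell}\big(m_k|v_k-v^\ell|\big)\lesssim\ell .
\]
Since $\lambda_k\to\infty$, it follows that $\|v^\ell-v^{\ell'}\|_{L^2(V)}\lesssim\ell$ for $\ell'<\ell$. Thus $v^\ell\to v$ in $L^2_{\rm loc}(Q_1\setminus\Pi)$, and for each fixed $\sigma$,
\begin{equation}\label{eq:modular}
\int_V\Psi_{k,\sigma}\big(m_k|v_k-v|\big)\to0 .
\end{equation}
In particular, $v_k\to v$ in measure. From $F_k(u_k;V)\le C_V$ we get $\int_{V\cap J_{v_k}}|[v_k]|\wedge1\le C_V/\lambda_k\to0$. Apply \eqref{eq:chain} to $v_k$, with $h$ the truncation at level $N$, and let $k\to\infty$ and then $N\to\infty$. This shows that the weak $L^2$ limit of $e(v_k)$ is the distributional symmetrized gradient of $v$. By Korn's inequality, $v$ is in $H^1$ on each half of $Q_1$. By lower semicontinuity, $\mu\ge\C e(v):e(v)\,\mathcal L^n$.

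We use \eqref{eq:comp} with $\tilde u_k^\pm:=a_k^\pm+m_k\tilde v^\pm$, where $\tilde v^\pm\in C^\infty(\R^n;\R^n)$. Write $\tilde v=\tilde v^\pm$ on $\{\pm x_n>0\}$. Then $\tilde D=\C e(\tilde v):e(\tilde v)\,\mathcal L^n$, and by \eqref{eq:modular} the last term of \eqref{eq:comp} is at most $C\sigma^{-2}\int_A|v-\tilde v|^2$.

Choose $s\in(2/3,3/4)$ with $D(\partial Q_s)=0$. Let $\phi$ equal $\phi^\pm\in C_c^\infty(Q_s;\R^n)$ on $\{\pm x_n>0\}$. We let $\tilde f\to f$ and $\tilde v\to v+\phi$ in $H^1$, and then $\sigma\to0$. This gives
\[
\int_{Q_s\setminus\Pi}\C e(v):e(v)\le\mu(Q_s)\le\int_{Q_s\setminus\Pi}\C e(v+\phi):e(v+\phi).
\]
Hence $\mu=\C e(v):e(v)\,\mathcal L^n$ in $Q_s$, and $v$ solves $\operatorname{div}\C e(v)=0$ in each half of $Q_s$ with zero traction on $\Pi$. The classical estimates at a flat boundary, obtained from Korn's inequality and difference quotients, give $\sup_{Q_{1/2}}|e(v)|\lesssim1$. This is \eqref{eq:bounded}.

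\emph{Step 6: Conclusion.} Let $\rho\le1/(8\Lambda^2)$, and let $y_k\in\Pi\cap B(0,1/4)$ converge to $y$. We define a profile $p_k^*$. Its values are the constants $b_k$ given by \eqref{eq:osc} for the balls $B(y\pm\rho e_n/2,\rho/6)$. Its normal is the unit vector parallel to $e_n+\sqrt{\eta_k}\,\vartheta(y)$. Then $|p_k^*-p_k|\lesssim\sqrt{\eta_k}$, and the values have changed only by $o(\eta_k)$.

Off the main crack, $w_{p_k^*}\le g(|[u_k]|)\lesssim w_{p_k}$. On it, we bound $w_{p_k^*}$ by $d_{p_k^*}$ and use \eqref{eq:tilt} with $b=\vartheta(y)$. Since $f$ is harmonic, we get, in the original variable,
\begin{equation}\label{eq:newE}
\limsup_k\frac{\E_{p_k^*}\big(u_k;B(r_ky_k,\Lambda^2\rho r_k)\big)}{\eta_k(\rho r_k)^{n-1}}\lesssim\rho^2+\rho^{1-n}\mu\big(\overline B(y,\Lambda^2\rho)\big).
\end{equation}
Apply Lemma \ref{lem:two} with the profile $p_k^*$ to the rescaled ball $B(y_k,\Lambda\rho)$, and let $y_k^*$ be the projection of $y_k$ onto the plane given by \eqref{eq:flat}. On this ball, the means of $|u_k-U_{0,p_k}|\wedge1$ and of $|u_k-U_{y_k^*,p_k^*}|\wedge1$ are at most $C(\rho)\sqrt{\eta_k}$. Hence $|y_k^*-y_k|\le C(\rho)\sqrt{\eta_k}$. So $(r_ky_k^*,p_k^*)$ is admissible in the definition of $X^*(r_ky_k)$, for a suitable $C_{\rm dec}=C(\rho)$.

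The first and third terms of $X_{p_k^*}(r_ky_k^*,\rho r_k)$ are controlled by \eqref{eq:newE} and \eqref{eq:flat}, and the second by \eqref{eq:osc}. As $\mu=D$ off $\Pi$, we arrive at
\begin{equation}\label{eq:final}
\limsup_k\frac{X^*(r_ky_k)}{\eta_k}\lesssim|\log\rho|^2\Big(\rho^\theta+\int_\rho^{1/4}\Big(\frac\rho t\Big)^\theta\,\frac{\mu(B(y,t))}{t^{n}}\dd t\Big).
\end{equation}

In case (2), \eqref{eq:bounded} bounds the right-hand side by $C\rho^\theta|\log\rho|^2$. In case (1), we may assume that the rescaled sets $Y_k$ converge to a $(\rho/16)$-separated set $Y\subset\Pi\cap\overline B(0,1/4)$. For $\rho\le t\le1/4$, \eqref{eq:strip} gives
\[
\rho^{n-1}\sum_{y\in Y}\mu(B(y,t))\lesssim t^{n-1}\mu\big(Q_{1/2}\cap\{|x_n|<t\}\big)\lesssim t^{n-1+\theta}|\log t|^2 .
\]
So the sum of \eqref{eq:final} over $Y$, multiplied by $\rho^{n-1}$, is at most $C\rho^\theta|\log\rho|^5$. The constant $C$ depends neither on $\rho$ nor on the sequence. Since $\beta<\theta$, we can fix $\rho$ at the outset so that $C\rho^\theta|\log\rho|^5\le\rho^\beta/2$. Both cases then give a contradiction.
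\end{proof}

\subsection{Uncracked balls}\label{sec:int}

\begin{proof}[Proof of Proposition \ref{prop:int}]
We repeat part of the argument with no main crack. That is, we take $w_p=W_p=g(|[u]|)$, $\Phi_p=0$, $K=\emptyset$ and $\chi_u=0$, and write $\E$ for the corresponding excess. The defect is now $F$. Corollary \ref{cor:model} holds with $t=-\infty$ by Lemma \ref{lem:korn}. Hence Proposition \ref{prop:glue} holds as well, with no central cubes.

Fix $\beta\in(\gamma,1)$. We claim that there are $\rho,\eps>0$ such that
\begin{equation}\label{eq:intdecay}
\frac{\E(u;B(y,\Lambda s))}{s^{n-1}}\le\eta\quad\text{and}\quad\frac s\eps\le\eta\le\eps s^\gamma\qquad\Longrightarrow\qquad\frac{\E(u;B(y,\Lambda\rho s))}{(\rho s)^{n-1}}\le\rho^\beta\eta .
\end{equation}
Take a sequence of counterexamples with $\eps\to0$. From each of them subtract the rigid motion given by Lemma \ref{lem:korn} on $B(y,\Lambda s)$, and rescale as in Subsection \ref{sec:decay}. By Lemma \ref{lem:korn} and \eqref{eq:affine}, estimates \eqref{eq:RkB} and \eqref{eq:Ra} hold with $a_k^\pm=0$ for all balls with $2\overline B\subset B(0,\Lambda)$. Inequality \eqref{eq:comp} holds without the terms containing $f$ and $\tilde f$. Step 5 of that subsection, applied in the whole cube, then shows that $D\le C\mathcal L^n$ in $Q_{1/2}$. So the last quotient in \eqref{eq:intdecay} is at most $C\rho\eta$ for large $k$. This is a contradiction for small $\rho$, and the claim follows.

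If $\eps_{\rm int}$ is small, we can start from any $y\in B(x,r/2)$ with $s=r/(2\Lambda)$ and $\eta=\eps s^\gamma$. Since $\gamma<\beta<1$, the implication \eqref{eq:intdecay} can be iterated. Thus $F(u;B(y,t))=O(t^{n-1+\beta})$ as $t\to0$. On the other hand, $F(u;\cdot)$ has positive $(n-1)$-density at $\HH$-a.e.\ point of $J_u$. Hence $\HH(J_u\cap B(x,r/2))=0$, and $u$ is smooth in $B(x,r/2)$ by Remark \ref{rem:smooth}.
\end{proof}

\appendix
\section{Existence of minimizers}\label{app}

The following statement is not used above. It shows that the theorems apply to solutions of the Dirichlet problem.

\begin{proposition}\label{prop:exist}
Let $\Omega\subset\subset\Omega'$ be bounded open sets and $u_0\in H^1(\Omega';\R^n)$. Then $F(\cdot;\Omega')$ has a minimizer among the functions $u\in GSBD(\Omega')$ with $u=u_0$ on $\Omega'\setminus\Omega$.
\end{proposition}

\begin{proof}
Along a minimizing sequence $(u_k)$, the quantity $\int|e(u_k)|+\int_{J_{u_k}}|[u_k]|\wedge1$ is bounded. The compactness theorem of {\sc Almi and Tasso} \cite{AT} gives a subsequence with the following properties. The set $A:=\{|u_k|\to\infty\}$ has finite perimeter, $u_k\to u$ a.e.\ outside $A$ for some $u\in GBD(\Omega')$ vanishing on $A$, and
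\[
\HH(\partial^*A\cap\Omega')\le\lim_{t\to\infty}\liminf_k\HH\big(\{|[u_k]|\ge t\}\big).
\]
Clearly $u=u_0$ outside $\Omega$.

Fix a direction $\xi$. On almost every line parallel to $\xi$, Fatou's lemma gives a subsequence of slices with bounded one-dimensional energy. These slices have a bounded number of jumps larger than $1$, and bounded variation away from them. Since $g(t)/t\to\infty$ as $t\to0$, the closure theorem \cite[Theorem 4.7]{AFP} applies. The slice of $u$ is therefore in $SBV_{\rm loc}$, and the derivatives converge weakly outside $A$. Hence $u\in GSBD(\Omega')$. Integrating over the lines as in the proof of \cite[Theorem 11.3]{DM}, we get $e(u_k)\rightharpoonup e(u)$ in $L^2(\Omega'\setminus A)$. So the bulk energy is lower semicontinuous.

Let $\lambda$ be a weak$^*$ limit of $g(|[u_k]|)\HH\res J_{u_k}$. The perimeter bound, applied on open subsets, gives $\lambda\ge(\sup g)\,\HH\res\partial^*A$. At $\HH$-a.e.\ $x\in J_u\setminus\partial^*A$, the set $A$ has density zero. Let $\Phi:=\Phi_{p(x)}$ be given by Proposition \ref{prop:cal}. Since $W_{p(x)}\ge0$, \eqref{eq:chain} shows that a weak$^*$ limit $\bar\Phi$ of $\Phi(u_k)$ satisfies
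\[
|\operatorname{div}\bar\Phi|\le\lambda+C_xh\,\mathcal L^n,
\]
where $h\in L^2$ is a weak limit of $|e(u_k)|$. Moreover, $\bar\Phi=\Phi(u)$ outside $A$. Blowing up at a point $x$ where $h\mathcal L^n$ has zero $(n-1)$-density, we find that the lower $(n-1)$-density of $\lambda$ is at least $g(|[u](x)|)$. Thus $\lambda\ge g(|[u]|)\HH\res J_u$, and $u$ is a minimizer.
\end{proof}

\end{document}
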